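\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\usepackage{hyperref}

\def\R{\mathbb{R}}
\def\U{\mathcal{U}}
\def\T{\mathcal{T}}
\def\ep{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}

\title{Densities at which only the ball floats in every position}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ulam asked whether a homogeneous solid which floats in every position must be a ball. We study the set
$$\U_d:=\{\delta\in(0,1)\ ;\ \text{every convex body of $\R^d$ floating in every position at density $\delta$ is a ball}\},$$
of which no element seems to have been known for $d\geq3$. Ryabogin proved that $1/2\notin\U_d$. We show that $\U_3$ nevertheless contains most densities near $1/2$, in the sense of Lebesgue measure. For every $d\geq 3$, we show that $\U_d$ has Hausdorff dimension one and contains explicit sequences. No symmetry, smoothness or closeness to a ball is assumed. The proofs rest on a penalized form of the problem, on a wave equation on the sphere and on an estimate for products of three spherical harmonics.
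\end{abstract}

\tableofcontents

\section{Introduction}
Let $\Omega\subset\R^d$ be a convex body, that is, a compact convex set with interior points, and let $\delta\in(0,1)$. For each unit vector $\xi$, exactly one cap $\Omega\cap\{x\cdot\xi\geq t\}$ has volume $\delta|\Omega|$. It is the immersed part of $\Omega$ when the body has uniform density $\delta$ and $\xi$ points downwards. We say that $\Omega$ {\it floats in every position at density $\delta$} if, for all $\xi$, the vector joining the centroid of $\Omega$ to that of the cap is parallel to $\xi$. In Problem 19 of the Scottish Book \cite{Ma}, S. Ulam asked whether such a solid is a ball.

The answer may depend on the density, so the object to describe is
$$\U_d:=\{\delta\in(0,1)\ ;\ \text{every convex body of $\R^d$ floating in every position at density $\delta$ is a ball}\}.$$
Exchanging a cap with its complement shows that $\U_d$ is invariant under $\delta\mapsto1-\delta$. For $d\geq3$, the main known results concern the density $1/2$, see \cite{Sc,Fa,FSWZ} and \cite{Ry1}:

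\begin{Theorem}[Schneider, Falconer; Ryabogin]
Let $d\geq3$. A centrally symmetric convex body which floats in every position at density $1/2$ is a ball. This fails without central symmetry, so that $1/2\notin\U_d$.
\end{Theorem}

The ball is also characterized in the limit of zero density \cite{Mo,Ry2}. In $\R^3$, F. Wegner \cite{We2} found formal non-spherical solutions near the densities given by the zeros of certain Legendre functions. In the plane there are counterexamples \cite{Au,We1}, and there are rigidity results when the wetted fraction of the perimeter is $1/3$, $1/4$ or $1/6$, see \cite{BMO,AKZ}. As far as we know, it has remained open whether $\U_d$ is non-empty for some $d\geq3$, that is, whether Ulam's question has an affirmative answer for even one density. We prove that it has. In the original three-dimensional setting we obtain the following.

\begin{Theorem}\label{th3}
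There exist $\ep>0$ and $C>0$ such that, for $0<r<1/2$, the set $[\frac12-r,\frac12+r]\setminus\U_3$ is contained in a set of Lebesgue measure at most $Cr^{1+\ep}$.
\end{Theorem}

To state our result in any dimension, we write densities below $1/2$ in the form
$$\delta_d(\sigma):=\int_\sigma^{\pi/2}\cos^d\varphi\,d\varphi\Big/\int_{-\pi/2}^{\pi/2}\cos^d\varphi\,d\varphi,\qquad 0<\sigma<\frac\pi2 .$$
At this density, the center of the unit ball lies at height $\sin\sigma$ above the water.

\begin{Theorem}\label{thd}
For $d\geq3$ and $\kappa\in(0,1]$ there exists $\sigma_0>0$ with the following property. If $0<\sigma<\sigma_0$ and
\begin{equation}\label{dio}
|\sin k\sigma|\geq\kappa/k\quad\text{for all integers $k\equiv d\pmod 2$ with }k\sigma>\pi/2,
\end{equation}
then $\delta_d(\sigma)\in\U_d$.
\end{Theorem}

It follows that $\U_d$ has Hausdorff dimension one (Corollary \ref{cor}). It also follows that, for every large integer $m$, balls are the only convex bodies of $\R^3$ floating in every position at density
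$$\frac12-\frac34\sin\frac{\pi}{2m}+\frac14\sin^3\frac{\pi}{2m}.$$

Our strategy bears some resemblance to the work of C. Bianchini, A. Henrot and T. Takahashi on the elastic energy \cite{BHT}. They describe a set of attainable values by replacing a constraint with a penalization. They then ask, using Fourier modes, for which values of the parameter the disk is the solution. (The two subjects meet in the plane, where Wegner's floating curves satisfy the same differential equation for the curvature as the minimizers of \cite{BHT}, see \cite{BLPT}.) Here the attainable set is $\{(|E|,\int_Ex\,dx)\ ;\ E\subset\Omega\}$, and the penalized problem is
\begin{equation}\label{pen}
\max_{E\subset\Omega}\Big(\int_Ex\cdot\xi\,dx-t|E|\Big).
\end{equation}
We freeze $t$ at the value $\tau=\sin\sigma$ which corresponds to the ball. The maximum is then linear in the indicator function of $\Omega$ and is governed by a wave equation. The price of freezing $t$ is a duality gap, which turns out to be negligible.

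Let us explain informally the role of the density $1/2$. A perturbation of the ball with frequency $n$ and amplitude $a$ produces, after normalization, a linear term which small divisors can reduce to about $a/n^2$, and a quadratic term of size $\tau a^2$. Convexity forces $a\leq C/n^2$. The problem is therefore exactly critical, and the linear term wins when $\tau$ is small. Moreover, when $\tau$ is small {\it but not zero}, every solution is close to a ball. For a typical density the divisors are slightly worse, and a further gain is needed. We find it, for $d=3$, in the fact that three spherical harmonics cannot interact strongly unless their degrees form an almost flat triangle. Small divisors of this kind are classical in linear problems, see \cite{BD,Ru}, and convexity was used to control high frequencies near the ball in \cite{ANRY}.

\medskip
Section \ref{secpen} deals with problem \eqref{pen} and with the wave equation. Section \ref{secgeom} contains two geometric facts, and Section \ref{secball} the analysis near the ball. The theorems are proved in Section \ref{secU}, and the estimate on spherical harmonics in the Appendix.

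\subsection{Notations}
We fix $d\geq3$. The unit ball is $B$, the unit sphere is $S$, and $\nabla$, $\Delta$, $\langle\cdot,\cdot\rangle$ are the gradient, the Laplacian and the $L^2$ product on $S$. For a function $f$ on $S$, $f_n$ is its component in the space $\mathcal H_n$ of spherical harmonics of degree $n$, and $\Pi_Lf=\sum_{n\leq L}f_n$. A finite sum of spherical harmonics is called a polynomial. We refer to \cite{Gr} for these notions. Sobolev norms are written $\|f\|_\alpha=\|(1-\Delta)^{\alpha/2}f\|_{L^2}$. The letters $C,c$ denote positive constants depending only on $d$, and $X\asymp Y$ means $cY\leq X\leq CY$.

A convex body $\Omega$ is {\it normalized} if its centroid is the origin and $|\Omega|=|B|$. We then write its radial function as $1/(1+u)$. Thus $1+u$ is the restriction to $S$ of the gauge function of $\Omega$, which is convex. We set
$$h:=\|u\|_{-2}.$$
If $\|u\|_{L^\infty}\leq1/2$, then $\Omega\supset\frac23B$ and $|\nabla u|\leq3/2$.

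\section{The penalized problem}\label{secpen}
\subsection{Optimality conditions}
Let $\Omega$ be normalized. Problem \eqref{pen} is solved by the cap $\Omega\cap\{x\cdot\xi\geq t\}$, and its value is
$$U(\xi,t):=\int_\Omega(x\cdot\xi-t)_+\,dx .$$
The volume of the cap is $V=-\partial_tU$. The measure of its base is $A=-\partial_tV$, which is positive and continuous as long as the hyperplane meets the interior of $\Omega$. For $0<v<|B|$ define $T(\xi,v)$ by $V(\xi,T(\xi,v))=v$. Then
\begin{equation}\label{W}
W(\xi,v):=\max_{E\subset\Omega,\ |E|=v}\int_Ex\cdot\xi\,dx=\min_{t\in\R}\big(U(\xi,t)+vt\big).
\end{equation}
The minimum is attained at $T(\xi,v)$, and $\partial_vW=T$.

We write $U_B(t)$, $V_B(t)$, $A_B(t)$ for the functions associated with the ball, so that $V_B(\sin\sigma)=\delta_d(\sigma)|B|$. We set
$$D(\xi,t):=U(\xi,t)-U_B(t),\qquad \Gamma(\xi,t):=U(\xi,t)+tV_B(t)-W(\xi,V_B(t)).$$
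The function $\Gamma$, defined for $|t|<1$, is the gap produced by using the multiplier of the ball in \eqref{W}. Since $U(-\xi,t)=U(\xi,-t)-t|B|$ and $V_B(t)+V_B(-t)=|B|$, we have
\begin{equation}\label{sym}
\Gamma(-\xi,t)=\Gamma(\xi,-t).
\end{equation}
The following condition is classical, see \cite{HSW,We2}.

\begin{Proposition}\label{opt}
Assume that $\Omega$ is normalized and floats in every position at density $\delta_d(\sigma)$, and let $\tau=\sin\sigma$. Then $W(\cdot,V_B(\tau))$ is constant on $S$, and hence so is $D(\cdot,\tau)-\Gamma(\cdot,\tau)$.
\end{Proposition}
\begin{proof}
We omit the second argument of $W$. The integral of $x$ over the immersed cap in direction $\xi$ is parallel to $\xi$, so it equals $W(\xi)\xi$. This cap is a competitor in \eqref{W} for any direction $\xi'$, whence $W(\xi')\geq W(\xi)(1-\frac12|\xi-\xi'|^2)$. Exchanging $\xi$ and $\xi'$ gives $W(\xi)-W(\xi')=O(|\xi-\xi'|^2)$, and $W$ is constant.
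\end{proof}

\subsection{A wave equation}
To a polynomial $g$ we associate, for $\theta\in S$ and $|s|<1$,
\begin{equation}\label{G}
G(\theta,s):=\int_S(\theta\cdot\xi-s)_+\,g(\xi)\,d\xi=\sum_na_n(s)g_n(\theta).
\end{equation}
By the Funk--Hecke formula,
$$a_n(s)=|S^{d-2}|\int_s^1(y-s)P_n(y)(1-y^2)^{(d-3)/2}\,dy,$$
where $P_n$ is the Legendre polynomial of dimension $d$, with $P_n(1)=1$. On functions of $y=\theta\cdot\xi$ the Laplacian acts as $(1-y^2)\partial_y^2-(d-1)y\partial_y$. Applying this to $(y-s)_+$ in the sense of distributions, we find
\begin{equation}\label{wave}
(1-s^2)G_{ss}+(d-1)sG_s=\Delta G+(d-1)G,
\end{equation}
that is,
\begin{equation}\label{ode}
(1-s^2)a_n''+(d-1)sa_n'+(n-1)(n+d-1)a_n=0.
\end{equation}
At $s=0$, this equation and its derivative read
$$(n-1)(n+d-1)a_n(0)=-|S^{d-2}|P_n(0),\qquad n(n+d-2)a_n'(0)=-|S^{d-2}|P_n'(0).$$
In terms of rising factorials, $|P_{2m}(0)|=(\frac12)_m/(\frac{d-1}2)_m$ and $|P_{2m+1}'(0)|=(\frac32)_m/(\frac{d-1}2)_m$. Therefore
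\begin{equation}\label{init}
\begin{array}{lll}
|a_n(0)|\asymp n^{-d/2-1},&a_n'(0)=0&\text{for even }n\geq2,\\[2pt]
a_n(0)=0,&|a_n'(0)|\asymp n^{-d/2}&\text{for odd }n\geq3 .
\end{array}
\end{equation}
For $n=0,1$ we have $a_n(0)>0>a_n'(0)$.

The numbers $a_n(\sin\sigma)$ are our small divisors. To describe them, let $\nu_n=n+\frac{d-2}2$ and $Q(\sigma)=\frac{d(d+2)}{4\cos^2\sigma}$. For $n\geq2$ let $\vartheta_n$ solve
\begin{equation}\label{prufer}
\vartheta_n'=\nu_n-\nu_n^{-1}Q\sin^2\vartheta_n,\qquad \vartheta_n(0)=\pi/2\ \text{ ($n$ even)},\quad \vartheta_n(0)=0\ \text{ ($n$ odd)}.
\end{equation}
We set $\lambda_n=\lambda_n(\sigma):=|\sin\vartheta_n(\sigma)|$ for $n\geq2$, and $\lambda_0=\lambda_1=1$.

\begin{Lemma}\label{div}
For $0<\sigma\leq c$ and all $n\geq0$:
\begin{enumerate}
\item[(i)] $|a_n(\sin\sigma)|\asymp(1+n)^{-d/2-1}\lambda_n$;
\item[(ii)] $|\sin2\nu_n\sigma|\leq2\lambda_n+C\sigma/(1+n)$;
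\item[(iii)] if $\nu_n\sigma\leq\pi/4$, then $\lambda_n\geq c$ for even $n$, and $\lambda_n\geq cn\sigma$ for odd $n$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The cases $n=0,1$ are clear. By \eqref{ode}, the function $y(\sigma)=(\cos\sigma)^{-d/2}a_n(\sin\sigma)$ satisfies $y''+\nu_n^2y=Qy$. The substitution $y=R\sin\vartheta_n$, $y'=\nu_nR\cos\vartheta_n$ gives \eqref{prufer} and $|R'/R|\leq Q/\nu_n$. Since $|R(0)|\asymp n^{-d/2-1}$ by \eqref{init}, (i) follows. Next,
$$-C\sigma/n\leq\vartheta_n(\sigma)-\vartheta_n(0)-\nu_n\sigma\leq0 .$$
This gives (ii), and (iii) for even $n$. For odd $n$ we have $0\leq\vartheta_n\leq\nu_n\sigma$. Hence $\vartheta_n'\geq\nu_n(1-Q\sigma^2)\geq\nu_n/2$, and (iii) follows.
\end{proof}

We shall evaluate $G$ on graphs which are only Lipschitz. The usual energy estimate on spacelike surfaces does this without loss of derivatives.

\begin{Lemma}\label{energy}
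Let $\zeta:S\to[-\frac12,\frac12]$ be Lipschitz with $|\nabla\zeta|\leq\frac12$, and let $[Z]_\zeta$ denote the $L^2$ norm of $\theta\mapsto Z(\theta,\zeta(\theta))$. Then
$$[G]_\zeta+[G_s]_\zeta\leq C\|g\|_{-d/2},\qquad [G_{ss}]_\zeta\leq C\|g\|_{1-d/2}.$$
In particular $|a_n(s)|+|a_n'(s)|\leq C(1+n)^{-d/2}$ for $|s|\leq1/2$.
\end{Lemma}
\begin{proof}
By \eqref{wave}, both $Z=G$ and $Z=G_s$ satisfy $(1-s^2)Z_{ss}=\Delta Z+O(|Z|+|Z_s|)$. Put
$$e=\tfrac12\big((1-s^2)Z_s^2+|\nabla Z|^2+Z^2\big),\qquad X=Z_s\nabla Z .$$
For $|s|\leq1/2$ we have $|\partial_se-\operatorname{div}X|\leq Ce$ and $|X\cdot\nabla\zeta|\leq\frac23e$. For $r\in[0,1]$ let
$$I(r)=\int_S(e+rX\cdot\nabla\zeta)(\theta,r\zeta(\theta))\,d\theta\asymp\int_Se(\theta,r\zeta(\theta))\,d\theta .$$
The divergence of the Lipschitz field $\theta\mapsto\zeta(\theta)X(\theta,r\zeta(\theta))$ has integral zero. Hence
$$I'(r)=\int_S\zeta\,(\partial_se-\operatorname{div}X)(\theta,r\zeta(\theta))\,d\theta\leq CI(r).$$
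Thus $[Z]_\zeta+[Z_s]_\zeta\leq C(\|Z(\cdot,0)\|_1+\|Z_s(\cdot,0)\|_0)$. We conclude by \eqref{init} and \eqref{ode}.
\end{proof}

\section{Geometric properties}\label{secgeom}
\subsection{Densities close to one half}
The non-spherical solutions of density $1/2$ are not limits of solutions of other densities:

\begin{Proposition}\label{close}
For every $\eta>0$ there is $\sigma_0>0$ such that, if $0<\sigma<\sigma_0$, every normalized convex body floating in every position at density $\delta_d(\sigma)$ satisfies $\|u\|_{L^\infty}\leq\eta$.
\end{Proposition}
\begin{proof}
Let $\Omega$ be normalized and float in every position at a density $\delta\in[\frac14,\frac12)$. Let $b(\xi)$ be its width in direction $\xi$, and let $W_0$ be the constant value of $W(\cdot,\delta|B|)$. As the centroid is the origin, \eqref{W} gives
$$W_0=\min_t\int_\Omega\big((1-\delta)(x\cdot\xi-t)_++\delta(t-x\cdot\xi)_+\big)\,dx .$$
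Taking $t=0$ yields $W_0\leq|B|b(\xi)$. Comparison with a double cone gives $A(\xi,t)\leq d|B|/b(\xi)$. So, for every $t$, we have $|x\cdot\xi-t|\geq b(\xi)/(4d)$ on at least half of $\Omega$, and $W_0\geq cb(\xi)$. All the widths of $\Omega$ are therefore comparable. Since the volume is fixed, John's theorem shows that the diameter is at most $C$.

Now remove from $\Omega$ the immersed caps in directions $\xi$ and $-\xi$. Because $\delta<1/2$, a slab of positive volume remains. The integral of $x\cdot\xi$ over this slab is $0-W_0+W_0=0$. The hyperplane $\xi^\perp$ thus passes between the two caps, and
\begin{equation}\label{slab}
\delta|B|\leq V(\xi,0)\leq(1-\delta)|B|.
\end{equation}

Consider a sequence of such bodies with $\delta\to1/2$. By Blaschke's selection theorem, a subsequence converges to a normalized body, with radial function $\rho$, say. For this body $V(\cdot,0)=|B|/2$ by \eqref{slab}. Hence $U(\cdot,0)=W(\cdot,|B|/2)$, which is constant as a limit of constants. In polar coordinates, these two facts read
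$$a_n'(0)\,(\rho^d)_n=0,\qquad a_n(0)\,(\rho^{d+1})_n=0\qquad(n\geq1).$$
By \eqref{init} and $a_1'(0)\neq0$, the first shows that $\rho$ is even. The second then shows, as in \cite{Sc,Fa}, that $\rho$ is constant. So every limit is $B$, and the proposition follows.
\end{proof}

\subsection{A consequence of convexity}
The next lemma is a one-sided variant of the pointwise interpolation inequalities of \cite{MS}. Convexity plays the part of a bound on second derivatives.

\begin{Lemma}\label{interp}
Let $\Omega$ be normalized with $\|u\|_{L^\infty}\leq1/2$, and let $\phi=u-p$ with $\|p\|_{C^2(S)}\leq1$. Then
$$\|\phi\|_{L^4}^2+\|\nabla\phi\|_{L^8}^4\leq C\|\phi\|_{-2}.$$
If $d=3$, then also $\|\phi\|_{L^\infty}\leq C\|\phi\|_{-2}^{2/5}$.
\end{Lemma}
\begin{proof}
Let $\psi=(1-\Delta)^{-1}\phi$. Extend $\phi$ and $\psi$ to the shell $\{\frac12<|x|<3\}$ as homogeneous functions of degree one, and extend $\psi$ by zero outside. In the shell, $\phi=\psi-\sum_{i<j}(x_i\partial_j-x_j\partial_i)^2\psi$. In this proof $\nabla$ is the gradient in $\R^d$.

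Fix $1\leq|x|\leq2$ and $0<r\leq1/8$. Since the gauge function is convex, $f(y)=\phi(y)+C|y-x|^2$ is convex on $B(x,3r)$. Let $\chi_r$ be a standard radial mollifier supported in $B(0,r)$, and let $\bar\psi_r$ be the mean of $|\psi|$ on $B(x,3r)$. Two integrations by parts give
$$|f*\chi_r|\leq m:=C(r^2+r^{-2}\bar\psi_r)\quad\text{on }B(x,2r).$$
By Jensen's inequality, $f\leq m$ on $B(x,2r)$. For $|z|<r$ we thus have
$$f(x+z)\leq\tfrac12f(x)+\tfrac12f(x+2z)\leq\tfrac12f(x)+\tfrac12m .$$
Averaging against $\chi_r$ yields $f(x)\geq-3m$. By convexity, $|\nabla f(x)|\leq2m/r$ if $f$ is differentiable at $x$. Hence, for almost every $x$,
\begin{equation}\label{pointwise}
|\phi(x)|+r|\nabla\phi(x)|\leq C(r^2+r^{-2}\bar\psi_r).
\end{equation}
Since $\phi$ and $\nabla\phi$ are bounded by $C$, we may take $r=c|\phi(x)|^{1/2}$ or $r=c|\nabla\phi(x)|$ with $c$ small, when these numbers are not zero. This bounds $|\phi|^2+|\nabla\phi|^4$ by $C$ times the Hardy--Littlewood maximal function of $\psi$. The maximal theorem in $L^2$ gives the first claim. If $d=3$, then $\bar\psi_r\leq Cr^{-1}\|\phi\|_{-2}$ by homogeneity and the Cauchy--Schwarz inequality, and we take $r=c\|\phi\|_{-2}^{1/5}$ in \eqref{pointwise}.
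\end{proof}

\section{The ball}\label{secball}
In this section $\Omega\neq B$ is normalized, and $\|u\|_{L^\infty}$ is smaller than a suitable constant depending only on $d$. In particular $h>0$ is small. We set
$$L_0:=h^{-1/3},\qquad\alpha:=\frac d2-\frac14 .$$
By Lemma \ref{interp},
\begin{equation}\label{sizes}
\|u^2\|_0\leq Ch,\qquad\|u\|_0\leq Ch^{1/2},\qquad\|u-\Pi_{L_0}u\|_{-2}\leq Ch^{7/6}.
\end{equation}
Moreover, $|\Omega|=|B|$ means that $(1+u)^{-d}$ has mean one, so that
\begin{equation}\label{mean}
\Big|\int_Su\Big|\leq C\int_Su^2 .
\end{equation}
Our goal is to show that such a body can float in every position only if one of the divisors is very small.

\begin{Proposition}\label{local}
Assume that $\Omega$ floats in every position at density $\delta_d(\sigma)$, where $0<\sigma\leq c$. Let $M\geq1$ be such that $\lambda_n\geq1/(Mn)$ for all $n\leq L_0$ with $\nu_n\sigma>\pi/4$. Then
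$$M(\sigma+h^{1/24})\geq c .$$
\end{Proposition}

Two lemmas are needed. The first expands the value of the penalized problem.

\begin{Lemma}\label{expand}
Let $|t|\leq1/4$.
\begin{enumerate}
\item[(i)] For every polynomial $g$, with $G$ given by \eqref{G},
$$|\langle D(\cdot,t),g\rangle+\langle u,G(\cdot,t)\rangle|\leq C\|u^2\|_0\big(\|G(\cdot,t)\|_0+|t|\,\|g\|_{-d/2}\big).$$
\item[(ii)] $D(\cdot,t)=\sum_n\big(-a_n(t)u_n+b_n(u^2)_n\big)+\mathcal R$, with $|b_n|\leq C(1+n)^{-d/2}$ and $\|\mathcal R\|_{d/2-1}\leq C\|u^3\|_0$.
\item[(iii)] $\|\partial_tD(\cdot,t)\|_\alpha\leq Ch^{9/16}$ and $\|\partial_t^2D(\cdot,t)\|_{d/2-1}\leq Ch^{1/2}$.
\end{enumerate}
\end{Lemma}
\begin{proof}
In the coordinates $x=\theta/(1+z)$ we have
\begin{equation}\label{dual}
\langle D(\cdot,t),g\rangle=-\int_S\int_0^{u(\theta)}F(\theta,z)\,dz\,d\theta,\qquad F(\theta,z)=(1+z)^{-d-2}G(\theta,t(1+z)).
\end{equation}
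For $j=0,1,2$, Taylor's formula gives
\begin{equation}\label{taylor}
\int_0^uF\,dz=\sum_{i<j}\frac{u^{i+1}}{(i+1)!}\,\partial_z^iF(\theta,0)+\frac{u^{j+1}}{j!}\int_0^1(1-r)^j\partial_z^jF(\theta,ru)\,dr .
\end{equation}
The last term involves the graphs of $\zeta_r=t(1+ru)$, to which Lemma \ref{energy} applies.

We have $|\partial_zF|\leq C(|G|+|t||G_s|)$ and $[G]_{\zeta_r}\leq\|G(\cdot,t)\|_0+|t|\sup_{r'}[G_s]_{\zeta_{r'}}$. So (i) follows from the case $j=1$ and the Cauchy--Schwarz inequality. The case $j=2$ gives (ii), with $2b_n=(d+2)a_n(t)-ta_n'(t)$.

Differentiate \eqref{dual} once and twice in $t$. Formula \eqref{taylor} with $j=0$, applied to $\partial_tF$ and $\partial_t^2F$, gives
$$\|\partial_tD\|_{d/2}+\|\partial_t^2D\|_{d/2-1}\leq C\|u\|_0\leq Ch^{1/2}.$$
With $j=1$, applied to $\partial_tF$, it gives
$$|\langle\partial_tD,g\rangle|\leq|\langle u,G_s(\cdot,t)\rangle|+C\|u^2\|_0\|g\|_{1-d/2}\leq Ch\|g\|_{2-d/2}.$$
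Thus $\|\partial_tD\|_{d/2-2}\leq Ch$. By interpolation, $\|\partial_tD\|_\alpha\leq C(h^{1/2})^{7/8}h^{1/8}=Ch^{9/16}$.
\end{proof}

The second lemma says that the duality gap is negligible. Its proof is given after that of the proposition.

\begin{Lemma}\label{gap}
For $|t|\leq1/8$,
$$\|\Pi_{L_0}\Gamma(\cdot,t)\|_{d/2}+\|\Pi_{L_0}\partial_t\Gamma(\cdot,t)\|_{d/2-2}\leq Ch^{25/24}.$$
\end{Lemma}

\begin{proof}[Proof of Proposition \ref{local}]
Let $\tau=\sin\sigma$ and $\eta=M(\sigma+h^{1/24})$. By Lemma \ref{div}, for $1\leq n\leq L_0$,
\begin{equation}\label{inverse}
|a_n(\tau)|^{-1}\leq Cn^{d/2}\big(Mn^2+\tau^{-1}\mathbf 1_{n\text{ odd}}\big).
\end{equation}
Let $\phi=\sum_{1\leq n\leq L_0}\phi_n$ and $g=\sum\phi_n/a_n(\tau)$. Then $G(\cdot,\tau)=\phi$, and
$$\tau\|g\|_{-d/2}\leq C(M\tau\|\phi\|_2+\|\phi\|_0).$$
By Proposition \ref{opt}, $\langle D(\cdot,\tau),g\rangle=\langle\Gamma(\cdot,\tau),g\rangle$. By \eqref{sym}, the odd part of $\Gamma(\cdot,\tau)$ is $\frac12\int_{-\tau}^\tau\partial_t\Gamma(\cdot,t)\,dt$, which compensates the factor $\tau^{-1}$ in \eqref{inverse}. Lemma \ref{gap} therefore yields $|\langle\Gamma(\cdot,\tau),g\rangle|\leq CMh^{25/24}\|\phi\|_2$. With Lemma \ref{expand}(i) and \eqref{sizes}, we obtain
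\begin{equation}\label{key}
|\langle u,\phi\rangle|\leq C\|u^2\|_0\|\phi\|_0+C\eta h\|\phi\|_2 .
\end{equation}
Thanks to \eqref{sizes} and \eqref{mean}, this inequality extends to all polynomials $\phi$.

Suppose that $\eta$ is small. By duality, \eqref{key} gives $h\leq C\|u^2\|_0$. Applied to polynomials with $\Pi_k\phi=0$, it also gives
$$\|u-\Pi_ku\|_{-2}\leq C(k^{-2}+\eta)h\qquad(k\geq1).$$
We have $\|\Pi_ku\|_{C^2}\leq C_kh$, where $C_k$ depends on $k$ and $d$, and $h\leq\eta^{24}$. If $C_kh\leq1$, Lemma \ref{interp} applies to $u-\Pi_ku$, and
$$h\leq C\|u\|_{L^4}^2\leq C\|u-\Pi_ku\|_{L^4}^2+CC_k^2h^2\leq C(k^{-2}+\eta+C_k^2h)\,h .$$
Fix $k$ such that $Ck^{-2}\leq1/2$. The last inequality is then impossible when $\eta$ is below a constant depending only on $d$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{gap}]
Near the minimum point in \eqref{W} we replace $V$ by a polynomial in its second variable. The gap then becomes an analytic function of finitely many coefficients. We use that $\alpha>(d-1)/2$ and $\alpha\geq1$. Thus $H^\alpha(S)$ is an algebra embedded in $C^0(S)$, and it acts by multiplication on $H^{\alpha-1}(S)$.

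Let $\ell=h^{17/32}$. For $|y|\leq1$ put
$$f_\xi(y):=\frac{V_B(t)-V(\xi,t+\ell y)}{\ell A_B(t)}=\frac{V_B(t)-V_B(t+\ell y)}{\ell A_B(t)}+\frac{\partial_tD(\xi,t+\ell y)}{\ell A_B(t)}.$$
The first term on the right is $y+O(\ell)$. By Lemma \ref{expand}(iii), the second is $O(h^{1/32})$ in $H^\alpha$, hence uniformly. So the increasing function $f_\xi$ has a zero $y_\xi\in(-1,1)$, and $T(\xi,V_B(t))=t+\ell y_\xi$. From \eqref{W} and $\partial_vW=T$ we get
\begin{equation}\label{gapformula}
\Gamma(\xi,t)=-\ell^2A_B(t)\min_{|y|\leq1}\int_0^yf_\xi,\qquad \partial_t\Gamma(\xi,t)=\ell A_B(t)\big(f_\xi(0)+y_\xi\big).
\end{equation}

Let $\mathcal I$ be Lagrange interpolation at $d+1$ fixed points of $[-1,1]$, one of which is $0$. Write
$$\mathcal If_\xi(y)=p_{\mathbf c}(y):=y+\sum_{i=0}^dc_iy^i,\qquad\mathbf c=(c_0(\xi),\dots,c_d(\xi)).$$
Then $c_0=f_\xi(0)$. For $i\geq1$, $c_i$ is a fixed linear combination of values of $f_\xi(y)-y-f_\xi(0)$. Lemma \ref{expand}(iii) gives
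\begin{equation}\label{coef}
\|c_i\|_\alpha\leq Ch^{1/32}\quad(i\geq0),\qquad\|c_i\|_{\alpha-1}\leq Ch^{1/2}\quad(i\geq1).
\end{equation}

We claim that the error $\omega(\xi)=\max_{|y|\leq1}|f_\xi-\mathcal If_\xi|$ satisfies
\begin{equation}\label{error}
\|\ell\omega\|_0\leq C\ell^{d/2}h^{1/4}.
\end{equation}
The smooth first term of $f_\xi$ contributes $O(\ell^{d+1})$ to $\ell\omega$, which is admissible. For the second term, let $\chi=\mathbf 1_\Omega-\mathbf 1_B$. The function $\partial_tD(\xi,\cdot)$ has compact support, and its derivative is the Radon transform of $\chi$. Its Fourier transform is therefore $\hat\chi(r\xi)/(ir)$. The interpolation error of $y\mapsto e^{ir\ell y}$ is at most $C\min(1,|r\ell|^{d+1})$. By Fourier inversion and the Cauchy--Schwarz inequality, the contribution to $\ell\omega(\xi)$ is at most
$$C\int_\R\frac{|\hat\chi(r\xi)|}{|r|}\min(1,|r\ell|^{d+1})\,dr\leq C\ell^{d/2}\Big(\int_\R|\hat\chi(r\xi)|^2|r|^{d-1}dr\Big)^{1/2}.$$
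Plancherel's theorem and $\int\chi^2\leq C\|u\|_0\leq Ch^{1/2}$ now give \eqref{error}.

For small $\mathbf c$ we have $p_{\mathbf c}'\geq1/2$ on $[-1,1]$, and $p_{\mathbf c}$ has there a single zero $z(\mathbf c)$. The functions $z(\mathbf c)$ and $\Psi(\mathbf c)=\int_0^{z(\mathbf c)}p_{\mathbf c}$ are given by convergent power series, which vanish at $\mathbf c=0$ to order one and two respectively. Substituting \eqref{coef} in these series gives $\|z(\mathbf c)\|_\alpha\leq Ch^{1/32}$ and $\|\Psi(\mathbf c)\|_\alpha\leq Ch^{1/16}$. Since $c_0+z(\mathbf c)=-\sum_{i\geq1}c_iz(\mathbf c)^i$, we deduce
$$\|\Pi_{L_0}\ell^2\Psi(\mathbf c)\|_{d/2}\leq CL_0^{1/4}h^{9/8}=Ch^{25/24},\qquad\|\ell(c_0+z(\mathbf c))\|_{\alpha-1}\leq Ch^{17/16}.$$
The minimum in \eqref{gapformula} differs from $\Psi(\mathbf c)$ by at most $\omega$, and $|y_\xi-z(\mathbf c)|\leq2\omega$. By \eqref{error}, these differences contribute to the two norms of the lemma at most
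$$C(L_0\ell)^{d/2}\ell h^{1/4}\leq Ch^{69/64}\qquad\text{and}\qquad C(L_0\ell)^{(d-3)/2}\ell^{3/2}h^{1/4}\leq Ch^{67/64},$$
because $L_0\ell=h^{19/96}$ and $d\geq3$. All these exponents are at least $25/24$.
\end{proof}

\section{Description of the set $\U_d$ near one half}\label{secU}
\subsection{Any dimension}
\begin{proof}[Proof of Theorem \ref{thd}]
Suppose that a normalized body $\Omega\neq B$ floats in every position at density $\delta_d(\sigma)$. By Proposition \ref{close}, $\|u\|_{L^\infty}$ and $h$ are as small as we wish when $\sigma_0$ is small. If $\nu_n\sigma>\pi/4$, condition \eqref{dio} applies to $k=2\nu_n=2n+d-2$. For small $\sigma_0$, Lemma \ref{div}(ii) then gives $\lambda_n\geq c\kappa/n$. Proposition \ref{local} yields $\sigma+h^{1/24}\geq c\kappa$, which is false if $\sigma_0$ is small enough.
\end{proof}

\begin{Corollary}\label{cor}
\begin{enumerate}
\item[(i)] If $d$ is odd, then $\delta_d(\frac\pi{2m})\in\U_d$ for every large integer $m$.
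\item[(ii)] Let $\kappa\in(0,1]$, and let $E_\kappa$ be the set of $y\in(0,1)$ such that $\operatorname{dist}(ly,\mathbb Z)\geq\kappa/l$ for all integers $l\geq1$. For every integer $m\geq m_0(d,\kappa)$ and every $y\in E_\kappa$, we have $\delta_d(\frac\pi{m+y})\in\U_d$.
\item[(iii)] The intersection of $\U_d$ with any neighbourhood of $1/2$ has Hausdorff dimension one.
\end{enumerate}
\end{Corollary}
\begin{proof}
If $k>m$ is odd, then $|\sin\frac{k\pi}{2m}|\geq\sin\frac\pi{2m}\geq\frac1m>\frac1k$. This proves (i). For (ii), let $k>(m+y)/2$ and let $l$ be an integer nearest to $k/(m+y)$. Then $1\leq l\leq2k/(m+y)$, and
$$\Big|\sin\frac{k\pi}{m+y}\Big|\geq\frac{2|k-lm-ly|}{m+y}\geq\frac{2\kappa}{l(m+y)}\geq\frac\kappa k .$$
Finally, (iii) follows from (ii) and from Jarn\'\i k's theorem \cite{Ja}, which states that the Hausdorff dimension of $E_\kappa$ tends to $1$ as $\kappa\to0$.
\end{proof}

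\subsection{Dimension three}
Condition \eqref{dio} holds only on a set of measure zero. To go further we take $d=3$ and use the following estimate, proved in the Appendix.

\begin{Lemma}\label{tri}
Let $d=3$ and $\gamma=1/2000$. Let $k_1\leq k_2\leq k_3$, and let $Y_i\in\mathcal H_{k_i}$ have unit $L^2$ norm. Put $N_i=2k_i+1$ and $J=N_1+N_2-N_3$. The integral of $Y_1Y_2Y_3$ vanishes unless $J\geq1$, and in this case
$$\Big|\int_SY_1Y_2Y_3\Big|\leq C\Big(\frac{N_1}J\Big)^{1/3}\min\Big(1,\frac{N_3^{1-\gamma}}{N_1}\Big).$$
\end{Lemma}

\begin{proof}[Proof of Theorem \ref{th3}]
The number $\ep\in(0,1/16]$ will be fixed at the end. We call $\sigma$ {\it good} if
\begin{equation}\label{good}
\lambda_n(\sigma)\geq n^{-1-\ep}\ \text{ whenever }\nu_n\sigma>\frac\pi4,\qquad|\sin k\sigma|\geq k^{-1-\ep}\ \text{ whenever }k\sigma>\frac\pi2 ,
\end{equation}
where $n$ and $k$ are integers. For $\sigma\in[r/2,r]$ with $r$ small, only indices $n,k\geq c/r$ occur. For those, $\vartheta_n'\asymp n$ by \eqref{prufer}. The first inequality thus fails on at most $Cnr$ intervals, each of length at most $Cn^{-2-\ep}$, and the same holds for the second. Summing over $n$, $k$ and dyadic intervals, we see that the numbers in $(0,r]$ which are not good form a set of measure at most $C_\ep r^{1+\ep}$. The map $\delta_3$ is bi-Lipschitz near $0$ and $\U_3$ is symmetric. It is therefore enough to prove that $\delta_3(\sigma)\in\U_3$ for every small good $\sigma$.

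Suppose that a normalized body $\Omega\neq B$ floats in every position at such a density. By Proposition \ref{close}, $\|u\|_{L^\infty}$ and $h$ are as small as we wish. We write $X\lessapprox Y$ if $X\leq C_\ep h^{-C\ep}Y$, where $C$ is absolute and $C_\ep$ depends only on $\ep$. In particular $\log(1/h)\lessapprox1$. Below, all degrees $n,k,l$ are at most $L_0$, and we abbreviate $\bar n=2n+1$.

\medskip\noindent{\it Step 1: the divisors.}
Proposition \ref{local} applies with $M=h^{-\ep/3}$. As $Mh^{1/24}$ is small, it gives $\sigma\gtrapprox1$. With \eqref{good} and Lemma \ref{div}(iii), we infer
\begin{equation}\label{low}
\lambda_n\gtrapprox1/\bar n,\qquad|\sin j\sigma|\gtrapprox1/j\quad(1\leq j\leq3L_0).
\end{equation}
Define
$$w_n:=\big(\bar n\,|\sin\bar n\sigma|\big)^{1/3}.$$
Lemma \ref{div}(ii) and \eqref{low} give $|\sin\bar n\sigma|\lessapprox\lambda_n$. For $1\leq L\leq L_0$, the points $0$ and $\bar n\sigma$, $n\leq L$, are at mutual distances $\gtrapprox1/L$ modulo $\pi$. Hence $\sum_{n\leq L}|\sin\bar n\sigma|^{-1}\lessapprox L$. Summing over dyadic ranges of $n$ and using Lemma \ref{div}(i), we obtain
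\begin{equation}\label{weights}
w_n\gtrapprox1,\qquad\sum_nw_n^{-3}\lessapprox1,\qquad|a_n(\sin\sigma)|\gtrapprox\bar n^{-7/2}w_n^3 .
\end{equation}
Moreover, three resonant degrees cannot form an almost flat triangle. Indeed, in the notation of Lemma \ref{tri}, if $J\geq1$ then
$$\frac1J\lessapprox|\sin J\sigma|\leq\sum_{i=1}^3|\sin N_i\sigma|\leq\frac3{N_1}\max_iw_{k_i}^3 .$$
Consequently
\begin{equation}\label{flat}
(N_1/J)^{1/3}\lessapprox w_{k_1}w_{k_2}w_{k_3}.
\end{equation}

\medskip\noindent{\it Step 2: the equation.}
By Lemma \ref{interp}, $\|u^3\|_0\leq Ch^{7/5}$. The remainder in Lemma \ref{expand}(ii), taken at $t=\sin\sigma$, thus satisfies $\|\Pi_{L_0}\mathcal R\|_{3/2}\leq Ch^{16/15}$. Let $e_n=\bar n^{3/2}\|(\mathcal R-\Gamma(\cdot,t))_n\|_0$. By Lemma \ref{gap}, $(\sum e_n^2)^{1/2}\leq Ch^{25/24}$. Put
$$q_n:=\|(u^2)_n\|_0+e_n .$$
Proposition \ref{opt}, Lemma \ref{expand}(ii) and \eqref{weights}, together with \eqref{mean} for $n=0$, give
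\begin{equation}\label{un}
\|u_n\|_0\lessapprox\bar n^2w_n^{-3}q_n,\qquad\sum_nq_n^2\leq Ch^2 .
\end{equation}

\medskip\noindent{\it Step 3: the quadratic term.}
Let $0<\eta\leq1/24$ and $L=h^{-1/4-\eta}$. Let $\tilde u$ be the convolution of $u$ with Jackson's kernel. This is the probability density proportional to $(\sin\frac{mr}2/\sin\frac r2)^4$, where $r$ is the geodesic distance and $m=\lfloor L/2\rfloor$. Then $\tilde u$ has degree at most $L$, and $\|\tilde u_k\|_0\leq\|u_k\|_0$. The mean of $r$ for this kernel is at most $C/L$, so that $\|u-\tilde u\|_{L^4}\leq C\|\nabla u\|_{L^4}/L$. By Lemma \ref{interp},
$$\|u^2-\tilde u^2\|_0\leq2\|u\|_{L^4}\|u-\tilde u\|_{L^4}\leq Ch^{3/4}/L=Ch^{1+\eta}.$$
For $k,l\leq L$, the function $(\tilde u_k\tilde u_l)_n$ vanishes unless $n\leq2L$. In that case $L/\bar k$, $L/\bar l$ and $L/\bar n$ are at least $1/5$, and Lemma \ref{tri} and \eqref{flat} give
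$$\|(\tilde u_k\tilde u_l)_n\|_0\lessapprox w_n\min\Big(1,\frac{L^{1-\gamma}}{\bar n}\Big)\cdot\frac L{\bar k}\,w_k\|u_k\|_0\cdot\frac L{\bar l}\,w_l\|u_l\|_0 .$$
Summing over $k$ and $l$, we find
\begin{equation}\label{qn}
q_n\lessapprox h^{1+\eta}+w_n\min\Big(1,\frac{L^{1-\gamma}}{\bar n}\Big)\beta(L)^2,\qquad\beta(L):=\sum_{k\leq L}\frac L{\bar k}\,w_k\|u_k\|_0 .
\end{equation}
By \eqref{un}, \eqref{weights} and the Cauchy--Schwarz inequality,
\begin{equation}\label{beta}
\beta(L)^2\lessapprox L^2\sum_{k\leq L}\bar k^2w_k^{-1}q_k^2\lessapprox L^4h^2 .
\end{equation}

\medskip\noindent{\it Step 4: conclusion.}
We use \eqref{qn} twice. First take $\eta=\eta_1:=\gamma/24$. Then $L^{5-\gamma}h^2\leq h^{3/4+\eta_1}$, and \eqref{beta} gives
\begin{equation}\label{first}
\bar nq_n\lessapprox w_n\,(\bar n+h^{-1/4})\,h^{1+\eta_1}.
\end{equation}
Now take $\eta=\eta_2:=2\eta_1/25$ and the corresponding $L$. By H\"older's inequality, \eqref{un}, \eqref{first} and \eqref{weights},
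$$\sum_{k\leq L}\bar k^2w_k^{-1}q_k^2\leq\Big(\sum_{k\leq L}\bar k^2q_k^2\Big)^{4/5}\Big(\sum_{k\leq L}\bar k^2w_k^{-5}q_k^2\Big)^{1/5}\lessapprox L^2h^{2+2\eta_1/5}.$$
Hence $\beta(L)^2\lessapprox L^4h^{2+2\eta_1/5}=h^{1+\eta_2}$, and \eqref{qn} yields $q_n\lessapprox w_nh^{1+\eta_2}$ for all $n\leq L_0$. Going back to \eqref{un} and \eqref{sizes}, we arrive at
$$h^2=\|u\|_{-2}^2\lessapprox h^{7/3}+\sum_nw_n^{-6}q_n^2\lessapprox h^{2+2\eta_2}.$$
In other words $1\leq C_\ep h^{2\eta_2-C\ep}$, with $C$ and $\eta_2$ absolute. We fix $\ep$ so that $C\ep\leq\eta_2$. For small $\sigma$ the number $h$ is small, and we have a contradiction.
\end{proof}

\begin{Remark}
The thresholds in our results are not explicit, because Proposition \ref{close} is obtained by compactness. The results say nothing about densities far from $1/2$. For $d\geq4$ we do not know whether $\U_d$ contains a set of positive measure.
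\end{Remark}

\section{Appendix}
This section contains the proof of Lemma \ref{tri}. We give $S$ its invariant probability measure and complexify the spaces $\mathcal H_k$. Let $\T(Y_1,Y_2,Y_3)=\int_SY_1Y_2Y_3$, let $\|\T\|$ be the Hilbert--Schmidt norm of this trilinear form, and let $N=N_3$. The form vanishes unless $k_3\leq k_1+k_2$, that is $J\geq1$, and $k_1+k_2+k_3=2p$ is even. We assume both conditions.

\medskip\noindent{\it Step 1: a first bound.}
The addition theorem and Adams' formula \cite{Ad} give
$$\frac{\|\T\|^2}{N_1N_2N_3}=\frac12\int_{-1}^1P_{k_1}P_{k_2}P_{k_3}=\frac{\varpi_{p-k_1}\varpi_{p-k_2}\varpi_{p-k_3}}{(2p+1)\varpi_p},\qquad\varpi_m=4^{-m}\binom{2m}m\asymp(1+m)^{-1/2}.$$
Since $1+p-k_1\geq cN$, $1+p-k_2\geq cN_1$ and $1+p-k_3\geq cJ$, we obtain
\begin{equation}\label{HS}
\|\T\|^2\leq CN(N_1/J)^{1/2}.
\end{equation}
By Schur's lemma, the bilinear form $\T(\cdot,\cdot,Y_3)$ has squared Hilbert--Schmidt norm $\|\T\|^2/N$. Hence
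$$|\T(Y_1,Y_2,Y_3)|\leq C(N_1/J)^{1/4},$$
in agreement with the bilinear estimate of \cite{BGT}. Note that $J\leq N_1$. If $J\leq N^{1-12\gamma}$, then $(J/N_1)^{1/12}\leq\min(1,N^{1-\gamma}/N_1)$ and the lemma follows. It also follows when $N$ is bounded. So we assume that $N$ is large and $J>N^{1-12\gamma}$, and it suffices to show that $|\T(Y_1,Y_2,Y_3)|\leq CN^{-\gamma}$.

\medskip\noindent{\it Step 2: coherent states.}
We use the concentration of invariant tensors on closed configurations of vectors, as in \cite{LS}. For $z\in S$, let $\Phi_{k,z}\in\mathcal H_k$ be a unit vector of weight $k$ for the rotations about $z$. It is unique up to a phase. By Schur's lemma, $Y=(2k+1)\int_S\langle Y,\Phi_{k,z}\rangle\Phi_{k,z}\,dz$ for $Y\in\mathcal H_k$. Therefore
\begin{equation}\label{coherent}
|\T(Y_1,Y_2,Y_3)|\leq\|\T\|\int_{S\times S\times S}K(z_1,z_2,z_3)\,F_1(z_1)F_2(z_2)F_3(z_3),
\end{equation}
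where
$$F_i(z)=N_i^{1/2}|\langle Y_i,\Phi_{k_i,z}\rangle|,\qquad K=(N_1N_2N_3)^{1/2}\,|\T(\Phi_{k_1,z_1},\Phi_{k_2,z_2},\Phi_{k_3,z_3})|/\|\T\| .$$
The functions $F_i$ and $K$ have unit $L^2$ norm, $F_i\leq N^{1/2}$, and $K$ is invariant under simultaneous rotations.

Let $Z=k_1z_1+k_2z_2+k_3z_3$ be non-zero and let $\omega=Z/|Z|$. Decompose each $\Phi_{k_i,z_i}$ according to the weights $m_i$ of the rotations about $\omega$. In the model $\mathcal H_k\simeq\operatorname{Sym}^{2k}\mathbb C^2$, the vector $\Phi_{k,z}$ is a $2k$-th tensor power. Hence the squared norms of the components give to $k_i+m_i$ the binomial law with parameters $2k_i$ and $(1+z_i\cdot\omega)/2$. For the product law, $m_1+m_2+m_3$ has mean $|Z|$. By invariance, only the components with $m_1+m_2+m_3=0$ contribute to $\T$. Hoeffding's inequality thus gives
$$K^2\leq N^3\exp\big(-|Z|^2/(k_1+k_2+k_3)\big).$$
Let $R=N^{1/2+\gamma}$ and $\Sigma=\{|Z|\leq R\}$. The complement of $\Sigma$ contributes at most $CN^{-1}$ to \eqref{coherent}.

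On $\Sigma$, the length $|k_1z_1+k_2z_2|$ differs from $k_3$ by at most $R$. This confines the uniformly distributed variable $z_1\cdot z_2$ to an interval of length $CNR/N_1^2$. Given $z_1$ and $z_2$, the point $z_3$ lies in a cap of measure at most $C(R/N)^2$. Thus $|\Sigma|\leq CN^{-3/2+27\gamma}$, and
\begin{equation}\label{L1}
\int_\Sigma K\leq|\Sigma|^{1/2}\leq CN^{-3/4+14\gamma}.
\end{equation}
Likewise, on $\Sigma$ and for $i\neq j$, the length $|k_iz_i+k_jz_j|$ is at distance at least $(J-1)/2-R\geq cJ$ from both $|k_i-k_j|$ and $k_i+k_j$. Hence $1\pm z_i\cdot z_j\geq c(J/N)^2$, and the angle $r_{ij}$ between $z_i$ and $z_j$ satisfies
\begin{equation}\label{angle}
\sin r_{ij}\geq cN^{-24\gamma}.
\end{equation}

\medskip\noindent{\it Step 3: circular means.}
Let $\mathcal M_r$ be the mean over circles of geodesic radius $r$. We need the following spherical form of an estimate going back to \cite{St}:
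\begin{equation}\label{circ}
|\langle\mathcal M_rf,g\rangle|\leq\frac C{\sin r}\,\|f\|_{L^{14/9}}\|g\|_{L^{14/9}}.
\end{equation}
For $j\geq0$ let $\mathcal P_j$ be the Poisson operator with multipliers $(1-2^{-j})^n$, so that $\mathcal P_0$ is the mean. Its kernel is at most $C2^{-j}(2^{-j}+|\theta-\theta'|)^{-3}$, whose integral along any circle is at most $C2^j$. So $\mathcal M_r(\mathcal P_{j+1}-\mathcal P_j)$ has norm at most $C2^j/\sin r$ from $L^1$ to $L^\infty$. By Bernstein's inequality $|P_n(\cos r)|\leq(n\sin r)^{-1/2}$, its norm on $L^2$ is at most
$$\sup_{n\geq1}\ (n\sin r)^{-1/2}\min(1,n2^{-j})\leq2^{-j/2}/\sin r .$$
By the Riesz--Thorin theorem, its norm from $L^{14/9}$ to $L^{14/5}$ is at most $C2^{-j/14}/\sin r$. Summing over $j$ proves \eqref{circ}.

\medskip\noindent{\it Step 4: conclusion.}
For $(z_1,z_2,z_3)\in\Sigma$, H\"older's inequality, \eqref{circ} and \eqref{angle} give
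$$\int_{SO(3)}\prod_{i=1}^3F_i(\varrho z_i)\,d\varrho\leq\prod_{i<j}\big\langle\mathcal M_{r_{ij}}F_i^{3/2},F_j^{3/2}\big\rangle^{1/3}\leq CN^{24\gamma}\prod_{i=1}^3\|F_i\|_{L^{7/3}}\leq CN^{3/14+24\gamma}.$$
Since $K$ and $\Sigma$ are invariant, we may average over rotations in \eqref{coherent}. By \eqref{HS}, $\|\T\|\leq CN^{1/2+3\gamma}$. Together with \eqref{L1}, this yields
$$|\T(Y_1,Y_2,Y_3)|\leq CN^{\frac12-\frac34+\frac3{14}+41\gamma}+CN^{-1}\leq CN^{-\frac1{28}+41\gamma}\leq CN^{-\gamma},$$
which proves Lemma \ref{tri}. \qed

\end{document}
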